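\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\numberwithin{thm}{section}
\numberwithin{equation}{section}

\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\Leg}{\operatorname{Leg}}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Symp}{\operatorname{Sp}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\red}{\operatorname{red}}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\OO}{\mathcal O}

\title[Obstructions to deforming Legendrian curves]{
Obstructions to deforming Legendrian curves:\\
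Murphy's law in $\PP^3$ and minimal surfaces in the $4$-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to smooth factors, the singularities of the scheme of
smooth connected Legendrian curves in the complex projective $3$-space.
They are exactly the singularities of schemes of finite type over
$\QQ$, nilpotent structure included. For the proof we transfer the
deformations of a projective manifold to a Legendrian curve, by a
symplectic reduction of its conormal bundle. As an application we show
that the same singularities appear topologically in the space of closed
immersed minimal surfaces in the round $4$-sphere, and that the
obstructions to integrating Jacobi fields on such a surface can begin at
an arbitrarily high order.
\end{abstract}

\maketitle

\section{Introduction}

Let $\omega$ be a symplectic form on $\CC^4$. The formula
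$\vartheta_w(\dot w)=\omega(w,\dot w)$ defines a contact form
$\vartheta\in H^0(\PP^3,\Omega^1(2))$, and a smooth curve
$C\subset\PP^3$ is called {\em Legendrian} (or a {\em contact curve}) if
$\vartheta$ restricts to zero on $C$. The smooth connected Legendrian
curves are parametrised by a closed subscheme
$$
\Leg\PP^3\subset\Hilb^{sc}\PP^3
$$
of the Hilbert scheme of smooth connected curves
(cf.~\S\ref{subsec:legendrian}). Bryant \cite{Bryant} proved that every
compact Riemann surface is isomorphic to such a curve, and that the
twistor fibration $\pi:\PP^3\to S^4$ maps each of them to an immersed
minimal surface in the round $4$-sphere.

This paper is concerned with the local structure of $\Leg\PP^3$. Its
tangent space at $[C]$ is $H^0(C,\OO_C(2))$, and it is nonsingular there
if $H^1(C,\OO_C(2))=0$ (cf.~Merkulov \cite{Merkulov}). Spaces of
Legendrian maps from a fixed Riemann surface have been studied, mainly
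with regard to their dimension and connectedness, by Chi and Mo
\cite{Chi-Mo}, Chi \cite{Chi} and Loo \cite{Loo}. As far as we know,
the problem of which singularities can occur when
$H^1(C,\OO_C(2))\neq0$ has remained open.

For curves with no contact condition, Mumford \cite{Mumford} found a
generically non-reduced component of $\Hilb^{sc}\PP^3$. Vakil
\cite{Vakil} proved {\em Murphy's law}, i.e., the occurrence of every
singularity of finite type over $\mathbb Z$, for smooth curves in
projective spaces of unbounded dimension. Using a theorem of Wahl
\cite{Wahl}, he also proved it for plane curves with nodes and cusps.
These lift to Legendrian curves in the flag $3$-fold, which is birational
to $\PP^3$ as a contact manifold \cite{Bryant}. However the birational map
changes the contact line bundle along the curves, and it does not
preserve their deformation spaces. We show that Murphy's law holds for
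Legendrian curves in $\PP^3$ itself.

For complete local $\CC$-algebras $R$ and $R'$ we write $R\sim R'$ if
$$
R[[x_1,\dots,x_a]]\simeq R'[[y_1,\dots,y_b]]
$$
for some $a,b\ge0$. For a smooth projective variety $Z$, we denote by
$R_Z$ the base ring of its semiuniversal deformation.

\begin{thm}\label{thm:main1}
Let $Z$ be a smooth connected complex projective variety of dimension at
least $3$ with $H^1(Z,\OO_Z)=H^2(Z,\OO_Z)=0$. Then there exists a smooth
connected Legendrian curve $C\subset\PP^3$, not a line, such that
$$
\widehat\OO_{\Leg\PP^3,[C]}\sim R_Z .
$$
\end{thm}

Applying this to blow-ups of projective spaces along Vakil's curves, we
obtain a complete answer to the problem above.

\begin{cor}\label{cor:murphy}
For a complete local $\CC$-algebra $R$ the following are equivalent.
\begin{enumerate}
\item $R\sim\widehat\OO_{\Leg\PP^3,[C]}$ for some smooth connected
Legendrian curve $C$.
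\item $R\sim\widehat\OO_{S_\CC,s}$ for some scheme $S$ of finite type
over $\QQ$ and some $s\in S(\CC)$.
\end{enumerate}
\end{cor}

\begin{ex}
Let $Z$ be the blow-up of $\PP^3$ along a general curve of Mumford's
component (of degree $14$ and genus $24$). Then the curve $C$ of
Theorem~\ref{thm:main1} lies on a generically non-reduced component of
$\Leg\PP^3$. Taking $S=\Spec\QQ[x]/(x^k)$ in Corollary~\ref{cor:murphy},
we get components of every multiplicity $k$.
\end{ex}

Now let $f:\Sigma\to S^4$ be a minimal immersion of a closed oriented
surface. We denote by $\mathcal M_f$ the germ at $f$ of the space of
{\em all} minimal immersions of $\Sigma$ modulo reparametrisation, and by
$\mathcal K_f$ the space of normal Jacobi fields
(cf.~\S\ref{sect:minimal}). A Jacobi field is {\em integrable} if it is
the velocity of a smooth family of minimal immersions, and $f$ is
{\em full} if its image lies in no great $3$-sphere. The smoothness of
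such spaces and the integrability of Jacobi fields have been studied
above all for harmonic maps $S^2\to S^4$. Bolton and Woodward
\cite{Bolton-Woodward} proved that the full maps of small degree form
manifolds, while Lemaire and Wood \cite{Lemaire-Wood} found non-integrable
Jacobi fields along maps which are not full. In arbitrary genus we have
the following comparison. Its second part is closely related to the
computation of the second variation by Montiel and Urbano
\cite{Montiel-Urbano}.

\begin{thm}\label{thm:main2}
Let $C\subset\PP^3$ be a smooth connected Legendrian curve, and put
$f:=\pi|_C$. Then the twistor projection induces
\begin{enumerate}
\item a homeomorphism of germs $(\Leg\PP^3,[C])\to\mathcal M_f$ in the
classical topology, and
\item an $\mathbb R$-linear isomorphism $T_{[C]}\Leg\PP^3\to\mathcal K_f$,
under which the velocities of smooth arcs in $\Leg\PP^3$ correspond to
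the integrable Jacobi fields.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:minimal}
In each of the following cases there exists a full minimal immersion $f$
of a closed oriented surface in the round $S^4$ with the stated property.
\begin{enumerate}
\item Given a scheme $S$ of finite type over $\QQ$ and $s\in S(\CC)$, the
germ $\mathcal M_f\times(\CC^a,0)$ is homeomorphic to
$(S(\CC),s)\times(\CC^b,0)$ for some $a,b$.
\item $\mathcal M_f$ is a smooth family, and each of its members has
nullity $\dim\mathcal M_f+2$.
\item Given an integer $k$, every Jacobi field of $f$ is the velocity of a
family $f_t$ with mean curvature $O(t^k)$, but some Jacobi field of $f$
is not integrable.
\end{enumerate}
\end{cor}

In these results the genus is not bounded and the conformal structure is
allowed to vary. We make no assertion about minimal spheres, or about the
singularities of $\Hilb^{sc}\PP^3$ itself.

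The curve in Theorem~\ref{thm:main1} is obtained by two known operations.
One is the extension of a conormal variety to a Legendrian subvariety of a
projective space, and the other is the symplectic reduction by general
hyperplanes. In this form both are due to Buczy\'nski \cite{Buczynski},
who generalized constructions of Bryant \cite{Bryant} and of Landsberg and
Manivel \cite{Landsberg-Manivel}. What we add is the comparison of the
deformation spaces.

The paper is organized as follows. In \S\ref{sect:preliminaries} we
collect facts on Legendrian deformations, blow-ups and twistor lifts. In
\S\ref{sect:reduction} we construct $C$ from a sufficiently ample
embedding of $Z$, and compare the cohomology of $\OO_C(2)$ with that of
the normal bundle of $Z$ (cf.~Proposition~\ref{prop:key}). In
\S\ref{sect:deformations} we show that the construction is compatible with
obstructions, and prove Theorem~\ref{thm:main1} and
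Corollary~\ref{cor:murphy}. Minimal surfaces are treated in
\S\ref{sect:minimal}.

\section{Preliminaries}\label{sect:preliminaries}

We work over $\CC$, and $\PP(V)$ denotes the space of lines in $V$. For a
closed subscheme $Z$ of a projective space, $\Hilb_Z$ and $\Def_Z$ are
the functors of its embedded and abstract deformations over local Artin
$\CC$-algebras. Throughout, $A'\to A$ is a surjection of such algebras
whose kernel $\mathfrak a$ is killed by the maximal ideal of $A'$. A
morphism $F\to G$ of functors is {\em smooth} if
$F(A')\to F(A)\times_{G(A)}G(A')$ is surjective for every $A'\to A$. In
that case a hull of $F$ is a power series ring over a hull of $G$.

Suppose that $Z$ is smooth with normal bundle $N_Z$, and let
$Z_A\in\Hilb_Z(A)$. Then liftings of $Z_A$ to $A'$ exist locally, and they
form a torsor under $N_Z\otimes\mathfrak a$. We write $Z''-Z'$ for the
difference of two local liftings. See \cite{Sernesi} for these facts. By
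GAGA we may use the classical topology for local arguments.

\subsection{Legendrian deformations}\label{subsec:legendrian}

A family $\mathcal C\subset\PP^3\times T$ of smooth curves is
{\em Legendrian} if the image of $\vartheta$ in
$\Omega^1_{\mathcal C/T}(2)$ is zero. Since $H^1(C,K_C(2))=0$ for every
smooth curve $C\subset\PP^3$, the direct image of this sheaf is locally
free and commutes with base change. Hence the Legendrian families are
represented by the zero scheme $\Leg\PP^3$ of a section of a vector bundle
on $\Hilb^{sc}\PP^3$. If we take the standard form $\omega$, this scheme
is defined over $\QQ$. We denote by $\Leg_C$ its local functor at $[C]$.

For a Legendrian curve $C$, the contact form induces a homomorphism
$\vartheta:N_C\to\OO_C(2)$. By the holomorphic Darboux theorem, each point
of $C$ has local coordinates $(x,y,p)$ in $\PP^3$ such that, in a suitable
trivialization of $\OO(2)$,
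\begin{equation}\label{eqn:darboux}
\vartheta=dy-p\,dx,\qquad C=\{y=p=0\}.
\end{equation}
The next lemma is well known (cf.~\cite{Merkulov}).

\begin{lem}\label{lem:torsor}
Let $C_A\in\Leg_C(A)$, and let $C'$ be a Legendrian lifting of $C_A$ to
$A'$ over an open set $U\subset C$. Then $C''\mapsto\vartheta(C''-C')$ is
a bijection from the set of Legendrian liftings over $U$ onto
$H^0(U,\OO_C(2))\otimes\mathfrak a$. In particular
$T_{[C]}\Leg\PP^3\simeq H^0(C,\OO_C(2))$.
\end{lem}

\begin{proof}
The assertion is local. In the coordinates \eqref{eqn:darboux}, a
deformation of $C$ is a graph $y=u(x)$, $p=v(x)$, and it is Legendrian if
and only if $v=du/dx$. Thus a Legendrian lifting is given by an arbitrary
lifting of $u$, and $\vartheta(C''-C')$ is the difference of the two
liftings of $u$.
\end{proof}

\subsection{Blow-ups}\label{subsec:blowup}

We use the following case of Vakil's theorem. It is obtained from the
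statement over $\mathbb Z$ by base change to $\CC$.

\begin{thm}[{Vakil \cite[Theorem 1.1]{Vakil}}]\label{thm:vakil}
Let $S$ be a scheme of finite type over $\QQ$ and $s\in S(\CC)$. Then
there exist $n\ge3$ and a smooth curve $Y\subset\PP^n$ such that
$\widehat\OO_{\Hilb\PP^n,[Y]}\sim\widehat\OO_{S_\CC,s}$.
\end{thm}

The passage from a curve to the blow-up along it goes back to Kodaira
\cite{Kodaira} and Mumford \cite{Mumford}. We include a proof of the form
we need.

\begin{lem}\label{lem:blowup}
Let $Y\subset\PP^n$ $(n\ge3)$ be a smooth curve and $\beta:Z\to\PP^n$ the
blow-up along $Y$. Then the morphism $\Hilb_Y\to\Def_Z$ given by blowing
up is smooth.
\end{lem}

\begin{proof}
Let $E$ be the exceptional divisor. Let $\beta_A:Z_A\to\PP^n_A$ be the
blow-up along $Y_A\in\Hilb_Y(A)$, with exceptional divisor $E_A$, and let
$Z'$ be a lifting of $Z_A$ to $A'$. We have
$H^1(Z,\beta^*T_{\PP^n})=H^1(\PP^n,T_{\PP^n})=0$, so $\beta_A$ extends to
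$\beta':Z'\to\PP^n_{A'}$. The sheaf $\OO_E(E)$ has no cohomology on the
fibres of $E\to Y$, so $E_A$ lifts to a relative Cartier divisor
$E'\subset Z'$.

The sheaves $\OO_Z$ and $\OO_Z(-E)$ have direct images $\OO_{\PP^n}$ and
$\mathcal I_Y$, and no higher direct images. Therefore the direct images
of $\OO_{Z'}$ and $\OO_{Z'}(-E')$ are flat over $A'$ and commute with base
change. It follows that $\mathcal I:=\beta'_*\OO_{Z'}(-E')$ is the ideal
of a flat lifting $Y'\subset\PP^n_{A'}$ of $Y_A$. By Nakayama's lemma,
$\mathcal I\cdot\OO_{Z'}=\OO_{Z'}(-E')$. Hence $\beta'$ factors through
the blow-up along $Y'$. The resulting morphism of flat $A'$-schemes is the
identity over $A$, so it is an isomorphism.
\end{proof}

\subsection{Twistor lifts}\label{subsec:twistor}

We recall the twistor correspondence from
\cite{Bryant,Friedrich,Eells-Salamon}. The fibration $\pi:\PP^3\to S^4$
identifies $\PP^3$ with the bundle of orthogonal complex structures $J$ on
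the tangent spaces of the unit sphere which induce a fixed orientation.
The horizontal distribution of the Levi-Civita connection is
$\ker\vartheta$. At a point $J$, the differential $d\pi$ is a complex
linear isomorphism from $\ker\vartheta$ onto $(T_{\pi(J)}S^4,J)$.

Let $f:\Sigma\to S^4$ be an immersion of a closed oriented surface. The
rotation by a right angle in the oriented tangent and normal planes is such
a complex structure $J$. This defines the {\em twistor lift}
$\tilde f:\Sigma\to\PP^3$. In an orthonormal frame $e_1$, $e_2=Je_1$, we
write the second fundamental form as
$$
h(e_1,e_1)=\mathbf H+\mathbf a,\qquad
h(e_2,e_2)=\mathbf H-\mathbf a,\qquad
h(e_1,e_2)=\mathbf b,
$$
where $\mathbf H$ is the mean curvature vector, and we put
$\eta:=\mathbf b-J\mathbf a$. The vertical part of $d\tilde f$ is
$\nabla J$, which is given by the tensor $h(v,Jw)-Jh(v,w)$. Thus it is
linear in $(\mathbf H,\eta)$, and vanishes if and only if
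$\mathbf H=\eta=0$. The image of the horizontal part of $d\tilde f$ is
always a complex line. Consequently $\tilde f$ is a holomorphic Legendrian
immersion if and only if $\mathbf H=\eta=0$. Conversely, if $C$ is a
smooth Legendrian curve, then $\pi|_C$ is an immersion whose twistor lift
is the inclusion of $C$.

The Gauss and Ricci equations give
$K=1+|\mathbf H|^2-|\mathbf a|^2-|\mathbf b|^2$ for the Gauss curvature,
and $K^\perp=2\langle J\mathbf a,\mathbf b\rangle$ for the normal
curvature. Hence $K+K^\perp=1+|\mathbf H|^2-|\eta|^2$. By integration we
obtain the classical identity (cf.~\cite{Friedrich})
\begin{equation}\label{eqn:area}
\Area(f)=2\pi\bigl(\chi(\Sigma)+e(f)\bigr)
+\int_\Sigma|\eta|^2-\int_\Sigma|\mathbf H|^2 ,
\end{equation}
where $e(f)$ is the Euler number of the normal bundle.

\section{Symplectic reduction of a conormal bundle}\label{sect:reduction}

Let $Z$ be as in Theorem~\ref{thm:main1}. We fix a high power $L$ of a
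very ample line bundle on $Z$. Since $\dim Z\ge3$, we may assume by the
theorems of Serre that
\begin{enumerate}
\renewcommand{\theenumi}{\alph{enumi}}
\item $H^1(Z,L)=0$ and $\Sym^2H^0(Z,L)\to H^0(Z,L^2)$ is surjective;
\item $H^i(Z,\bigwedge^jT_Z\otimes L^{-k})=0$ for $0\le i,j\le2$ and
$k=1,2$;
\item some section of $L$ defines a divisor with an ordinary double point.
\end{enumerate}
Put $V:=H^0(Z,L)^\vee$ and $m:=\dim V-1$, and embed $Z$ in $\PP(V)$. Let
$\widehat T\subset V\otimes\OO_Z$ be the bundle of tangent spaces to the
affine cone over $Z$. There are exact sequences
\begin{gather}
0\longrightarrow L^{-1}\longrightarrow\widehat T\longrightarrow
T_Z\otimes L^{-1}\longrightarrow0,\label{ses:tangent}\\
0\longrightarrow\widehat T\longrightarrow V\otimes\OO_Z\longrightarrow
Q\longrightarrow0,\qquad Q:=N_Z\otimes L^{-1}.\label{ses:Q}
\end{gather}
By (b) and \eqref{ses:tangent}, we have
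\begin{equation}\label{eqn:vanishing}
H^i(Z,\widehat T)=H^i\bigl(Z,\textstyle\bigwedge^2\widehat T\bigr)=0
\qquad(i\le2).
\end{equation}

\subsection{The compactified conormal bundle}\label{subsec:conormal}

We give $W:=V\oplus V^\vee$ the symplectic form
$$
\omega\bigl((z,\xi),(z',\xi')\bigr)=\xi(z')-\xi'(z).
$$
The subbundle $L^{-1}\oplus Q^\vee$ of $W\otimes\OO_Z$ defines morphisms
$$
Z\overset{q}{\longleftarrow}X:=\PP(L^{-1}\oplus Q^\vee)
\overset{\varphi}{\longrightarrow}\PP(W).
$$
Here $X$ is a smooth projective variety of dimension $m$. We put
$\OO_X(1):=\varphi^*\OO(1)$.

Let $w=(z,\xi)$ be a local generator of $\OO_X(-1)\subset W\otimes\OO_X$.
Both $z$ and $dz$ take values in $\widehat T$, which is annihilated by
$\xi$. Thus $\xi(z)=0$ and $\xi(dz)=0$. Differentiating the first
equation, we get $d\xi(z)=0$. Therefore
\begin{equation}\label{eqn:isotropic}
\xi(z)=0,\qquad\omega(w,dw)=0 .
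\end{equation}

\begin{lem}\label{lem:immersion}
There exists a closed subset $B\subset X$ of codimension at least $2$ such
that $\varphi$ is an injective immersion on $X\setminus B$. In particular
$\OO_X(1)$ is nef and big.
\end{lem}

\begin{proof}
Let $X_\infty:=\PP(Q^\vee)=\varphi^{-1}\PP(V^\vee)$, a divisor on $X$. The
projection $\PP(W)\setminus\PP(V^\vee)\to\PP(V)$ is a vector bundle, and
$\varphi$ identifies $X\setminus X_\infty$ with a subbundle of its
restriction to $Z$.

The divisor $X_\infty$ is the conormal variety of $Z$, and $\varphi$ maps
it onto the dual variety. The fibre over a hyperplane is the singular
locus of the corresponding hyperplane section. By (c) some fibre has an
isolated point, so this map is generically finite. By the biduality
theorem its general fibre is a linear space, so it is birational. Choose a
proper closed subset $B\subset X_\infty$ outside which
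$\varphi|_{X_\infty}$ is an embedding. At a point of
$X_\infty\setminus B$, the fibre direction $L^{-1}$ is transversal to
$X_\infty$, and $d\varphi$ maps it to a nonzero normal vector of
$\PP(V^\vee)$. Hence $\varphi$ is an immersion there.
\end{proof}

\subsection{Reduction to a curve}\label{subsec:curve}

Let $D\subset W$ be an isotropic subspace of dimension $m-1$. Then
$\omega$ induces a symplectic form on the $4$-dimensional space
$D^\perp/D$. We identify $\PP(D^\perp/D)$ with the contact manifold
$\PP^3$, and put
$$
C:=\varphi^{-1}\PP(D^\perp)\subset X .
$$
The following is a variant of Buczy\'nski's theorem on hyperplane sections
\cite{Buczynski}.

\begin{lem}\label{lem:curve}
If $D$ is general, then $C$ is a smooth curve disjoint from
$\varphi^{-1}\PP(D)$, and the induced morphism
$\psi:C\to\PP(D^\perp/D)$ is an embedding. Its image is Legendrian and is
not a line.
\end{lem}

\begin{proof}
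The group $\Symp(W)$ acts transitively on the isotropic subspaces of any
given dimension, and in particular on $\PP(W)$. The subspaces
$\PP(D^\perp)$ and $\PP(D)$ have codimensions $m-1$ and $m+3$. By
Kleiman's transversality theorem \cite{Kleiman}, $C$ is smooth of pure
dimension $1$, it does not meet $B$, and $\varphi^{-1}\PP(D)$ is empty.
The degree of $\OO_C(1)$ equals the degree of $\varphi(X)$. This is
greater than $1$, because $\varphi(X)\cap\PP(V)=Z$ is not a linear space.
By \eqref{eqn:isotropic}, we have $\psi^*\vartheta=0$.

Suppose that $\psi$ is not an embedding. Then it maps some subscheme
$\zeta\subset C$ of length $2$ to a reduced point. By
Lemma~\ref{lem:immersion}, $\varphi(\zeta)$ spans a $2$-dimensional
subspace $P_\zeta\subset W$, and $P_\zeta$ belongs to
$$
\Gamma_D:=\bigl\{P\subset D^\perp\bigm|\dim P=2,\ P\cap D\neq0\bigr\}.
$$
Every member of $\Gamma_D$ is isotropic. It is obtained by choosing a line
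$l\subset D$ and a line in $D^\perp/l$. Hence
$\dim\Gamma_D\le(m-2)+(m+1)=2m-1$.

On the other hand, the subschemes of length $2$ of $X\setminus B$ form an
irreducible variety of dimension $2m$. For a general one, $P_\zeta$ is not
isotropic. In fact $Z$ spans $\PP(V)$, so there are points $[z,0]$ and
$[0,\xi]$ of $\varphi(X)$ with $\xi(z)\ne0$. Therefore the set $\Gamma$ of
all isotropic planes of the form $P_\zeta$ has dimension at most $2m-1$.
It does not depend on $D$.

The isotropic planes in $W$ form a homogeneous variety of dimension
$4m-1$, and $\dim\Gamma+\dim\Gamma_D\le4m-2$. By Kleiman's theorem again,
$\Gamma\cap\Gamma_D=\emptyset$ for general $D$.
\end{proof}

From now on we fix such a $D$ and identify $C$ with $\psi(C)$. Then
$\OO_C(1)$ is the restriction of both $\OO_X(1)$ and $\OO_{\PP^3}(1)$.

\subsection{Comparison of cohomology}\label{subsec:cohomology}

For $k\ge0$ the sheaf $\OO_X(k)$ has direct image $\Sym^k(L\oplus Q)$ on
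$Z$, and no higher direct images. In particular
\begin{equation}\label{eqn:splitting}
q_*\OO_X(2)=L^2\oplus N_Z\oplus\Sym^2Q .
\end{equation}
Let $\kappa:N_Z\to q_*\OO_X(2)$ be the inclusion of the middle summand. If
we regard a local section $\nu$ of $N_Z$ as a homomorphism $L^{-1}\to Q$,
then
$$
\kappa(\nu)(z,\xi)=\xi(\nu(z)).
$$
By restriction to $C$ we get maps
$\kappa^i:H^i(Z,N_Z)\to H^i(C,\OO_C(2))$.

\begin{prop}\label{prop:key}
\begin{enumerate}
\item The curve $C$ is connected.
\item The space $H^0(C,\OO_C(2))$ is the sum of the images of $\kappa^0$
and of $\Sym^2W^\vee$.
\item The map $\kappa^1$ is injective.
\end{enumerate}
\end{prop}

\begin{proof}
The ideal $\mathcal I_C\subset\OO_X$ has a Koszul resolution whose $i$-th
term is a direct sum of copies of $\OO_X(-i)$, for $1\le i\le m-1$. Hence
$H^1(X,\mathcal I_C(k))=0$ provided that
\begin{equation}\label{eqn:koszul}
H^i(X,\OO_X(k-i))=0\qquad(1\le i\le m-1).
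\end{equation}
By Lemma~\ref{lem:immersion} and the Kawamata--Viehweg vanishing theorem,
we have $H^i(X,\OO_X(-j))=0$ for $j>0$ and $i<m$. Thus \eqref{eqn:koszul}
holds for $k=0$, which proves (1).

For $k=2$ it remains to check $i=1$ and $i=2$. We have
$H^2(X,\OO_X)=H^2(Z,\OO_Z)=0$ by assumption, and
$$
H^1(X,\OO_X(1))=H^1(Z,L)\oplus H^1(Z,Q).
$$
The first summand is zero by (a). The second is zero by \eqref{ses:Q},
since $H^1(Z,\OO_Z)=H^2(Z,\widehat T)=0$. Therefore
$H^1(X,\mathcal I_C(2))=0$. So the restriction map
$H^i(X,\OO_X(2))\to H^i(C,\OO_C(2))$ is surjective for $i=0$ and injective
for $i=1$. Now (3) follows from \eqref{eqn:splitting}.

For (2) it suffices to show that the global sections of the two outer
summands of \eqref{eqn:splitting} come from quadratic forms on $W$. For
$L^2$ this is (a). For $\Sym^2Q$ we use the exact sequence
$$
0\longrightarrow\textstyle\bigwedge^2\widehat T\longrightarrow
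\widehat T\otimes V\longrightarrow\Sym^2V\otimes\OO_Z\longrightarrow
\Sym^2Q\longrightarrow0
$$
deduced from \eqref{ses:Q}. By \eqref{eqn:vanishing} we have
$H^1(Z,\widehat T)=H^2(Z,\bigwedge^2\widehat T)=0$, and hence
$\Sym^2V\to H^0(Z,\Sym^2Q)$ is surjective.
\end{proof}

\section{Obstructions to deforming Legendrian curves}
\label{sect:deformations}

In this section we prove Theorem~\ref{thm:main1} and
Corollary~\ref{cor:murphy}. We keep the notation of
\S\ref{sect:reduction}. Let $G(A)$ be the group of symplectic
automorphisms of $W\otimes A$ which reduce to the identity of $W$. The
functor $G$ is pro-represented by a power series ring.

Let $Z_A\in\Hilb_Z(A)$ and $g\in G(A)$. Since $Z_A$ is smooth over $A$,
the construction of \S\ref{subsec:conormal} applies to its relative
tangent bundle. It gives a smooth deformation $X_A$ of $X$ and a morphism
$\varphi_A:X_A\to\PP(W)_A$. The equations \eqref{eqn:isotropic} hold on
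$X_A$, with $d$ the relative differential. Put
$$
C_A:=(g\circ\varphi_A)^{-1}\,\PP(D^\perp)_A .
$$
This subscheme of $X_A$ is defined by $m-1$ equations whose differentials
are independent along $C$, so it is smooth over $A$. The morphism
$C_A\to\PP(D^\perp/D)_A$ induced by $g\circ\varphi_A$ is a closed
embedding, because so is its closed fibre $\psi$. It is Legendrian, because
$\omega(gw,d(gw))=\omega(w,dw)=0$. Thus we have a morphism of functors
$$
\Phi:\Hilb_Z\times G\longrightarrow\Leg_C,\qquad(Z_A,g)\longmapsto C_A .
$$
The construction is local on $Z$. Namely, from an embedded deformation of
an open set $U\subset Z$ and from $g$, it produces a Legendrian
deformation of $C\cap q^{-1}(U)$. We denote this by $\Phi$ also.

\begin{lem}\label{lem:difference}
Let $Z'$ and $Z''$ be liftings of $Z_A$ to $A'$ over an open set
$U\subset Z$, and put $\nu:=Z''-Z'$. Let $g'$ and $g''=(1+\gamma)g'$ be
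liftings of $g$, where $\gamma\in\mathfrak{sp}(W)\otimes\mathfrak a$. Then
on $C\cap q^{-1}(U)$ we have
$$
\vartheta\bigl(\Phi(Z'',g'')-\Phi(Z',g')\bigr)
=2\kappa(\nu)+\omega(w,\gamma w),
$$
where the last term denotes the restriction of the quadratic form
$w\mapsto\omega(w,\gamma w)$.
\end{lem}

\begin{proof}
Let $C'\subset X'$ and $C''\subset X''$ be the two liftings of
$C_A\subset X_A$. All four are smooth over $A'$. Hence near a point of $C$
we can identify the two pairs by an isomorphism which is the identity over
$A$. Choose generators $w'=(z',\xi')$ and $w''=(z'',\xi'')$ of the two
tautological line bundles which agree over $A$. Let $w=(z,\xi)$ be their
common reduction to $X$, and write
$$
w''-w'=(\dot z,\dot\xi)\in W\otimes\OO_X\otimes\mathfrak a .
$$
The functions $z'$ and $z''$ take values in the cones over $Z'$ and $Z''$.
Therefore, by the definition of $\nu$, the class of $\dot z$ modulo
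$\widehat T$ is $\nu(z)$. Thus $\xi(\dot z)=\kappa(\nu)(w)$. Moreover
$\xi'(z')=\xi''(z'')=0$ by \eqref{eqn:isotropic}, and so
$\dot\xi(z)=-\xi(\dot z)$.

The normal field $C''-C'$ is represented by
$g''w''-g'w'=(\dot z,\dot\xi)+\gamma w$, which takes values in $D^\perp$
along $C$. The contact form of $\PP(D^\perp/D)$ is induced by $\omega$, so
its value on this field is
$$
\omega\bigl(w,(\dot z,\dot\xi)+\gamma w\bigr)
=\xi(\dot z)-\dot\xi(z)+\omega(w,\gamma w)
=2\kappa(\nu)(w)+\omega(w,\gamma w).
$$
This is the required formula.
\end{proof}

\begin{prop}\label{prop:smooth}
The morphism $\Phi$ is smooth.
\end{prop}

\begin{proof}
Let $C_A=\Phi(Z_A,g)$, and let $\widetilde C\in\Leg_C(A')$ be a lifting of
$C_A$. We have to find a lifting of $(Z_A,g)$ which is mapped to
$\widetilde C$. Fix a lifting $g'\in G(A')$ of $g$.

\medskip\noindent
{\bf Step 1.}\quad We show that $Z_A$ lifts to $A'$. Choose liftings
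$Z'_i$ over the members $U_i$ of an open covering of $Z$. The cocycle
$\nu_{ij}:=Z'_j-Z'_i$ represents the obstruction
$o\in H^1(Z,N_Z)\otimes\mathfrak a$. On $C\cap q^{-1}(U_i)$ put
$$
\sigma_i:=\vartheta\bigl(\Phi(Z'_i,g')-\widetilde C\bigr).
$$
By Lemma~\ref{lem:difference}, we have
$\sigma_j-\sigma_i=2\kappa(\nu_{ij})|_C$. Hence $\kappa^1(o)=0$, and $o=0$
by Proposition~\ref{prop:key}(3).

\medskip\noindent
{\bf Step 2.}\quad Let $Z'$ be a global lifting of $Z_A$, and put
$$
\sigma:=\vartheta\bigl(\widetilde C-\Phi(Z',g')\bigr)
\in H^0(C,\OO_C(2))\otimes\mathfrak a .
$$
The map $\gamma\mapsto\omega(w,\gamma w)$ is an isomorphism
$\mathfrak{sp}(W)\simeq\Sym^2W^\vee$. By Proposition~\ref{prop:key}(2) we
can therefore write $\sigma=2\kappa^0(\nu)+\omega(w,\gamma w)|_C$, with
$\nu\in H^0(Z,N_Z)\otimes\mathfrak a$ and
$\gamma\in\mathfrak{sp}(W)\otimes\mathfrak a$. Put $Z'':=Z'+\nu$ and
$g'':=(1+\gamma)g'$. Then
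$\vartheta(\widetilde C-\Phi(Z'',g''))=0$ by Lemma~\ref{lem:difference}.
Both liftings are Legendrian, so $\Phi(Z'',g'')=\widetilde C$ by
Lemma~\ref{lem:torsor}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
By Lemma~\ref{lem:curve} and Proposition~\ref{prop:key}(1), $C$ is a
smooth connected Legendrian curve and is not a line. The Euler sequence
and the vanishing of $H^1(Z,L)$ and $H^2(Z,\OO_Z)$ give
$H^1(Z,T_{\PP(V)}|_Z)=0$. So the forgetful morphism $\Hilb_Z\to\Def_Z$ is
smooth. Together with Proposition~\ref{prop:smooth}, this shows that both
arrows in
$$
\Def_Z\longleftarrow\Hilb_Z\times G\overset{\Phi}{\longrightarrow}\Leg_C
$$
are smooth. Hence the ring which pro-represents the middle functor is a
power series ring over $R_Z$, and also over
$\widehat\OO_{\Leg\PP^3,[C]}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:murphy}]
The scheme $\Leg\PP^3$ is obtained by base change from a scheme locally of
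finite type over $\QQ$, so (1) implies (2). Conversely, given $(S,s)$, take
$Y\subset\PP^n$ as in Theorem~\ref{thm:vakil}, and let $Z$ be the blow-up
along $Y$. Then $\dim Z\ge3$ and $H^i(Z,\OO_Z)=0$ for $i>0$. By
Lemma~\ref{lem:blowup}, we have $R_Z\sim\widehat\OO_{S_\CC,s}$. Now
Theorem~\ref{thm:main1} gives (1), with a curve $C$ which is not a line.
\end{proof}

\section{Minimal surfaces in the $4$-sphere}\label{sect:minimal}

Let $f:\Sigma\to S^4$ be a minimal immersion of a closed oriented surface.
Every immersion near $f$ is, up to a reparametrisation near the identity,
of the form $\exp_f(u)$ for a unique small normal field $u$. We define
$\mathcal M_f$ as the germ at $0$ of the set of those $u$ of class
$C^{2,\alpha}$ for which $\exp_f(u)$ is minimal. The space $\mathcal K_f$
is the kernel of the linearized mean curvature operator. Its dimension is
the {\em nullity} of $f$.

We recall the Lyapunov--Schmidt reduction for the area functional
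(cf.~\cite[\S2]{Simon}). Since the metric is real analytic, there are real
analytic maps
$$
v\longmapsto u(v)=v+O(|v|^2),\qquad v\longmapsto\Psi(v)\in\mathcal K_f,
$$
defined near $0\in\mathcal K_f$, with the following properties. The
Euler--Lagrange operator of the area takes the value $\Psi(v)$ at the
normal field $u(v)$, and $v\mapsto u(v)$ is a homeomorphism from
$(\Psi^{-1}(0),0)$ onto $\mathcal M_f$. Every point of $\Psi^{-1}(0)$ near
$0$ can be joined to $0$ by a piecewise analytic arc in $\Psi^{-1}(0)$.
Therefore {\em the area is constant on $\mathcal M_f$}.

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
(1)\quad By \S\ref{subsec:twistor}, the projection defines a continuous
map $(\Leg\PP^3,[C])\to\mathcal M_f$. For $f$ we have
$\mathbf H=\eta=0$. Let $f_1$ be a minimal immersion near $f$. It has the
same area and the same normal Euler number as $f$. Hence \eqref{eqn:area}
shows that $\eta=0$ for $f_1$ too. Thus the twistor lift $\tilde f_1$ is a
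holomorphic Legendrian immersion. It is $C^1$-close to the inclusion of
$C$, so it is an embedding, and its image is a point of $\Leg\PP^3$ near
$[C]$. This gives a continuous inverse.

(2)\quad In the coordinates \eqref{eqn:darboux}, a tangent vector of
$\Leg\PP^3$ is given by a holomorphic function $u_1(x)$. It is locally the
velocity of the family of Legendrian discs
\begin{equation}\label{eqn:discs}
y=t\,u_1(x),\qquad p=t\,\frac{du_1}{dx}.
\end{equation}
These discs project to minimal surfaces. So the normal part of the
projected velocity is a Jacobi field, and we get a linear map
$\rho:T_{[C]}\Leg\PP^3\to\mathcal K_f$. The discs \eqref{eqn:discs} are
the twistor lifts of their projections, and the normal variation of a
twistor lift is determined by the normal variation of the surface. Hence
$\rho$ is injective.

To prove surjectivity, let $v\in\mathcal K_f$ and put $f_t:=\exp_f(tv)$.
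The mean curvature satisfies $\mathbf H_t=O(t^2)$, so the first variation
formula gives $\Area(f_t)=\Area(f)+O(t^3)$. It follows from
\eqref{eqn:area} that $\int|\eta_t|^2=O(t^3)$. Since $\eta_t$ is smooth in
$t$ and $\eta_0=0$, this forces $\eta_t=O(t^2)$. Thus the vertical part of
$d\tilde f_t$ is $O(t^2)$. Consequently the tangent planes of $\tilde f_t$
are horizontal complex lines up to an error $O(t^2)$. Write the image of
$\tilde f_t$ locally as a graph
$$
y=t\,u_1(x)+O(t^2),\qquad p=t\,u_2(x)+O(t^2),
$$
with smooth complex valued functions $u_1,u_2$. Since the tangent planes
are complex to first order, $u_1$ and $u_2$ are holomorphic. Since they
are horizontal to first order, $du_1=u_2\,dx$. Hence the normal variation
of $\tilde f_t$ is a tangent vector of $\Leg\PP^3$, and $\rho$ maps it to
$v$.

Finally, a smooth arc in $\Leg\PP^3$ projects to a smooth family of
minimal immersions. Conversely, by (1), the twistor lifts of a smooth
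family of minimal immersions through $f$ form a smooth arc in
$\Leg\PP^3$. This proves the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:minimal}]
Given $(S,s)$, let $C$ be the curve constructed in the proof of
Corollary~\ref{cor:murphy}, and put $f:=\pi|_C$. By Artin's approximation
theorem \cite{Artin}, there is an isomorphism of complex analytic germs
\begin{equation}\label{eqn:germs}
(\Leg\PP^3,[C])\times(\CC^a,0)\simeq(S_\CC,s)\times(\CC^b,0).
\end{equation}
We check that $f$ is full. If its image lay in a great $3$-sphere, then
$\mathbf a$ and $\mathbf b=J\mathbf a$ would be linearly dependent over
$\mathbb R$, and hence zero. Then $f$ would be totally geodesic. The
twistor lift of a great $2$-sphere is a line, but $C$ is not a line.

(1)\quad This follows from \eqref{eqn:germs} and
Theorem~\ref{thm:main2}(1).

(2)\quad Take $S=\Spec\QQ[x]/(x^2)$. By \eqref{eqn:germs},
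$(\Leg\PP^3)_{\red}$ is nonsingular near $[C]$, say of dimension $d$, and
the tangent space of $\Leg\PP^3$ has dimension $d+1$ at every point near
$[C]$. By Theorem~\ref{thm:main2}, $\mathcal M_f$ is a smooth family of
real dimension $2d$ whose members have nullity $2d+2$.

(3)\quad We may assume that $k\ge1$. Let $\Lambda$ be the set of Gaussian
integers whose real and imaginary parts lie in $[-k,k]$. The plane curve
$$
S:\quad\prod_{\lambda\in\Lambda}(x_1-\lambda x_2)=0
$$
is defined over $\QQ$, and we take the origin for $s$. By
\eqref{eqn:germs}, the germ of $\Leg\PP^3$ at $[C]$ is a union of
nonsingular branches. In suitable linear coordinates $x_1,\dots,x_r$ on
$T_{[C]}\Leg\PP^3\simeq\mathcal K_f$, their tangent spaces are the
hyperplanes $P_\lambda=\{x_1=\lambda x_2\}$. By
Theorem~\ref{thm:main2}(2), the integrable Jacobi fields are exactly the
elements of $\bigcup_\lambda P_\lambda$. In particular some Jacobi field
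is not integrable, and so $\Psi$ is not identically zero.

Let $\Psi_j$ be the lowest nonzero homogeneous term of $\Psi$. Each vector
of $P_\lambda$ is the velocity of an arc in $\Psi^{-1}(0)$, so $\Psi_j$
vanishes on every $P_\lambda$. Fix $x_2\neq0$ and $x_3,\dots,x_r$, and
regard $\Psi_j$ as a polynomial in the real and imaginary parts of
$x_1/x_2$. It has degree at most $j$ and vanishes on the square grid
$\Lambda$, which has $2k+1$ points on each side. If $j\le2k$, it is
therefore zero for every such choice of $x_2,\dots,x_r$, contrary to
$\Psi_j\neq0$. Hence $j>2k$. For any $v\in\mathcal K_f$, the family
$f_t:=\exp_f(u(tv))$ then has velocity $v$ and mean curvature
$O(|\Psi(tv)|)=O(t^k)$.
\end{proof}

\begin{rmk}
Theorem~\ref{thm:main2} compares the underlying spaces and the tangent
spaces. It does not say that the equations $\Psi=0$ generate the ideal of
$\Leg\PP^3$. The nilpotent structure in Corollary~\ref{cor:murphy} is that
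of the scheme of Legendrian curves.
\end{rmk}

\end{document}
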